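\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\pE}{\widetilde{\mathbb E}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\SOS}{\operatorname{SOS}}
\newcommand{\sdim}{\operatorname{sdim}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cG}{\mathcal G}
\newcommand{\PH}{\Pi_{\mathcal H}}
\newcommand{\PD}{\Pi_{\mathcal D}}
\newcommand{\pto}{\stackrel{p}{\to}}

\title{Sharp thresholds for sum-of-squares beyond degree two}
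\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every $k\ge2$, we find the limiting value of the degree $2k$ sum-of-squares relaxation of a random tensor of order $2k$. Normalize so that the spectral certificate equals $2$ and the spectral detection threshold equals $1$. With a spike of strength $\theta$, the value then converges to $\max\{\theta,\lambda_k\}$ for an explicit $\lambda_k\in(1/2,1)$, with $\lambda_2\approx0.876$. The overlap of the optimizer with the spike jumps from zero to one at $\theta=\lambda_k$. Thus, unlike at degree two, the semidefinite program strictly beats the spectral threshold. The result is universal in the noise, and gives the sharp constants for refuting random $2k$-XOR and recovering planted $2k$-XOR with this relaxation. We also compute the statistical dimension of the cone of sums of squares in every even degree. This is the higher degree counterpart of the constant $1/4$ in ellipsoid fitting.
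\end{abstract}

\tableofcontents

\section{Introduction}
Given a polynomial $f$ of degree $2k$ in $d$ variables, the sum-of-squares (SoS) relaxation of degree $2k$ bounds its maximum on the cube $\{\pm1\}^d$ by
\[
\SOS(f):=\max_{\pE}\pE f .
\]
The maximum is over \emph{pseudo-expectations}. These are the linear functionals on polynomials of degree at most $2k$ such that $\pE1=1$, $\pE h^2\ge0$ for $\deg h\le k$, and $\pE[(x_i^2-1)h]=0$ for $\deg h\le2k-2$. The relaxation on a sphere is defined in the same way, with the single constraint $\|x\|_2^2=\mathrm{const}$.

We study this semidefinite program (SDP) for random $f$. Write $N=\binom dk$, $q=\binom{2k}k$ and $x_A=\prod_{i\in A}x_i$. For $x^*\in\{\pm1\}^d$, $\theta\ge0$ and independent standardized noise variables $w_A$, let
\begin{equation}\label{eq:model}
Y_A=\frac{\theta}{\sqrt N}\,x^*_A+w_A\quad(A\subset[d],\ |A|=2k),
\qquad
f_Y(x)=\frac q{N^{3/2}}\sum_AY_Ax_A .
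\end{equation}
This covers the even $p$-spin model, tensor PCA~\cite{MR}, and random and planted XOR formulas.

The simplest certificate is spectral. On the cube, $f_Y$ is at most the top eigenvalue of the $N\times N$ flattening, whose entry at disjoint $k$-sets $S,T$ is $Y_{S\cup T}/\sqrt N$. For Gaussian noise this eigenvalue tends to $2$ when $\theta\le1$ and to a larger limit when $\theta>1$~\cite{BCSvH}. For $k=1$ the SDP does no better: its value also leaves $2$ at $\theta=1$~\cite{MS}.

\begin{question}\label{q}
For $k\ge2$, what is the limit of $\SOS(f_Y)$, and at which $\theta$ does the relaxation find $x^*$?
\end{question}

Sharp answers for random SDPs have recently become available. The ellipsoid fitting conjecture was resolved by Koehler and Sohn~\cite{KS}, by de la Cerda, Potechin, Tulsiani and Xu~\cite{CPTX}, and by Misiakiewicz and Wen~\cite{MW}. Potechin and Xu~\cite{PX} then obtained sharp bounds for the Lov\'asz theta function of a random graph. Both problems are SoS relaxations of degree two.

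At higher degree, the leading constant is known for the Sherrington--Kirkpatrick model, where SoS gains nothing over the spectral bound~\cite{GJJPR}. For tensors, the exponent of $d$ is well understood~\cite{HSS,BGL,HKPRSS}, but the upper and lower bounds we know of differ by constant or logarithmic factors. One obstacle is that the constraints of a higher degree relaxation are deterministic symmetries of the moment matrix. There are no independent constraints to replace by Gaussian ones.

\subsection{Main results}
We answer Question~\ref{q} for every $k\ge2$. The constant $\lambda_k$ below is defined in~\eqref{eq:lambda}. It satisfies
\[
1>\lambda_2>\lambda_3>\cdots\to\tfrac12,\qquad \lambda_2\approx0.876,\qquad\lambda_3\approx0.691 .
\]

\begin{theorem}\label{thm:main}
Fix $k\ge2$ and $\theta\ge0$. Let the $w_A$ in~\eqref{eq:model} be independent, with mean zero, variance one, and $\max_A\E|w_A|^3=o(\sqrt N)$. Then, as $d\to\infty$,
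\[
\SOS(f_Y)\pto\max\{\theta,\lambda_k\}.
\]
Moreover, the following holds uniformly over maximizers $\pE$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $\theta<\lambda_k$, then $d^{-2}\,\pE\langle x,x^*\rangle^2\pto0$.
\item If $\theta>\lambda_k$, then $d^{-2}\,\pE\langle x,x^*\rangle^2\pto1$. In particular, the top eigenvector of $\pE xx^\top$ has asymptotically full correlation with $x^*$.
\end{enumerate}
\end{theorem}

The moment condition allows very sparse noise. Consider the XOR formula that contains each $2k$-set $A$ independently with a common probability, so that the expected number of clauses is $n$. The clause at $A$ is $x_A=b_A$, where independently $b_A=x_A^*$ with probability $(1+\epsilon)/2$ and $b_A=-x^*_A$ otherwise. The case $\epsilon=0$ is random XOR.

\begin{corollary}\label{cor:xor}
Let $n_*=k!\,d^k/(2k)!$. Suppose $n/d^k\to\infty$ and $\epsilon\sqrt{n/n_*}\to\theta\in[0,\infty)$. Then the degree $2k$ SoS value of the fraction of satisfied clauses is
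\[
\frac12+\frac{\max\{\theta,\lambda_k\}+o_{\mathbb P}(1)}2\sqrt{\frac{n_*}n},
\]
and \textup{(i)} and \textup{(ii)} of Theorem~\ref{thm:main} hold.
\end{corollary}

The same threshold governs tensor PCA on the sphere.

\begin{theorem}\label{thm:sphere}
Fix $k\ge2$ and $\theta\ge0$. Let $\cG\in(\R^d)^{\otimes2k}$ have i.i.d.\ $N(0,1)$ entries, let $u$ be a unit vector, and put $\alpha_d=\sqrt{k!/(2k)!}\,d^{k/2}$. The degree $2k$ SoS value on the unit sphere of
\[
\alpha_d^{-1}\langle\cG,x^{\otimes2k}\rangle+\theta\langle u,x\rangle^{2k}
\]
converges in probability to $\max\{\theta,\lambda_k\}$. Uniformly over maximizers, $\pE\langle u,x\rangle^2$ tends in probability to $0$ if $\theta<\lambda_k$ and to $1$ if $\theta>\lambda_k$.
\end{theorem}

We comment on the meaning and the scope of these statements.

First, SoS improves the spectral certificate by the factor $2/\lambda_k$, which is about $2.28$ for $k=2$ and tends to $4$. It also recovers the spike almost exactly on the interval $\lambda_k<\theta<1$, where the top eigenvalue of the flattening has the same limit as for pure noise. Neither effect occurs for $k=1$.

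Second, $\lambda_k$ is the threshold for the value and the overlap of this relaxation. It is not a computational barrier, since relaxations of higher degree lower the constant~\cite{WEM,KX}. We do not treat degrees above the order of the tensor, or tensors of odd order.

Finally, the method determines the size of the cone $\Sigma_{d,2k}$ of forms of degree $2k$ that are sums of squares. Identify forms with symmetric tensors under the Frobenius norm. The statistical dimension of a closed convex cone $C$ is $\sdim(C)=\E\|\Pi_Cg\|^2$, where $g$ is standard Gaussian. The ellipsoid fitting threshold is $\sdim(\Sigma_{d,2})\sim d^2/4$, which is half the ambient dimension.

\begin{theorem}\label{thm:cone}
For every $k\ge2$, with $\varsigma_k$ as in~\eqref{eq:varsigma},
\[
\sdim(\Sigma_{d,2k})=(\varsigma_k+o(1))\binom{d+2k-1}{2k},\qquad\varsigma_2\approx0.70 .
\]
\end{theorem}

By~\cite[Theorem~I]{ALMT}, this is the sharp threshold for the number of homogeneous Gaussian linear equations that a nonzero sum of squares can satisfy.

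\subsubsection{The explicit formulas}
Let $\nu$ be the semicircle law on $[-2,2]$. For $\omega\in[-2,2]$, set
\[
m_+(\omega)=\int(x-\omega)_+\,d\nu,\qquad m_-(\omega)=\int(\omega-x)_+\,d\nu,\qquad p(\omega)=\int x(x-\omega)_+\,d\nu .
\]
Let $\delta=\delta_k=2/q$, the reciprocal of the number of ways to cut a $2k$-set into two halves. The function $p$ decreases from $1$ to $0$. Let $\omega_k$ solve $p(\omega_k)=1-\delta$, and define
\begin{equation}\label{eq:lambda}
\lambda_k=\sqrt{\frac{(1-\delta)\,m_-(\omega_k)}{\delta\,m_+(\omega_k)}} .
\end{equation}
Next put $\chi=2^{-k}q$, and let $\omega_k'$ be the unique solution in $(-2,\omega_k)$ of the first equation in
\begin{equation}\label{eq:varsigma}
p\,m_-=\chi\,(p-1+\delta)\,m_+,\qquad\qquad\varsigma_k=\frac{1-p(\omega_k')}{\delta}.
\end{equation}
As a check, letting $\delta\to1$ in~\eqref{eq:lambda} gives the spectral value $2$. Setting $k=1$ in~\eqref{eq:varsigma} gives $\omega_1'=0$ and $\varsigma_1=1/2$.

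\subsubsection{Approximate and exact witnesses}
Let $\mathbb S$ be the space of symmetric matrices indexed by the $k$-subsets of $[d]$, and let $\tau=N^{-1}\Tr$. Let $\mathcal D\subset\mathbb S$ consist of the matrices supported on pairs of disjoint sets. Inside $\mathcal D$, let $\cH$ be the subspace on which the entry at $(S,T)$ depends only on $S\cup T$, and let $\cZ$ be its orthogonal complement in $\mathcal D$. Thus $\dim\cH=\delta\dim\mathcal D$. The noise defines $G\in\cH$ by $G_{S,T}=w_{S\cup T}/\sqrt N$.

A lower bound on the SoS value is witnessed by $H\in\cH$ with $I+H\succeq0$. An upper bound $\lambda$ is witnessed by $Z\in\cZ$ with $\lambda I-G+Z\succeq0$. We build both from one iteration. Its analysis controls all but $o(N)$ eigenvalues, so, as in~\cite{KS}, a separate step must make the approximate solution exact. The next theorem does this without using the form of the iteration.

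Signed permutations of the coordinates act on $w$ as on the monomials $x_A$, and on $\mathbb S$ by conjugation as on the monomials $x_S$. Call a map $w\mapsto X(w)\in\mathbb S$ \emph{regular} if it commutes with these actions and
\[
\|X(w)-X(w')\|_F\le LN^{-1/2}\|w-w'\|_2
\]
for some $L$ independent of $d$.

\begin{theorem}[Exactification]\label{thm:exact}
Let $k\ge2$, let $w$ be standard Gaussian, and let $X=X(w)$ be regular. Suppose that for a fixed $\eta>0$ the expected fraction of eigenvalues of $X$ below $-\eta$ tends to zero. Then there are random $H\in\cH$ and $Z\in\cZ$ with $\E\tau(H^2+Z^2)\to0$ such that, with probability tending to one,
\[
X+H\succeq-4\eta I\qquad\text{and}\qquad X+Z\succeq-4\eta I .
\]
\end{theorem}

\subsection{Further related literature}
\paragraph{Explicit witnesses.} The closest earlier works are~\cite{CPTX,PX}, which obtain sharp constants at degree two from explicit witnesses analyzed through graph matrices. Our count of indices in Section~\ref{sec:se} is the separator argument for graph matrices~\cite{AMP}. Because of Theorem~\ref{thm:exact}, we need only moments of fixed order.

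\paragraph{Message passing and freeness.} Our iteration has the divergence-free form of orthogonal and vector approximate message passing~\cite{MaP,RSF}, with a deterministic subspace in place of a Haar one. Diagram expansions of such iterations appear in~\cite{BLM,JP}. The principle that partial transposition creates semicircular and free matrices comes from~\cite{Aub,MiP}.

\paragraph{Universality.} The passage from Gaussian to general noise uses the idea of Koehler and Sohn~\cite{KS} of running a Lindeberg argument on a problem smoothed by the log-determinant barrier. Universality for the degree two relaxation was proved in~\cite{MS}.

\paragraph{Refutation and real algebraic geometry.} Spectral and SoS algorithms refute random XOR at the scale $n\approx d^k$ up to logarithms~\cite{AOW,RRS}. Blekherman~\cite{Ble} found the order of magnitude of the volume of a base of $\Sigma_{d,2k}$.

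\paragraph{Notation.} The integer $k$ is fixed, and $C$ denotes constants that depend only on $k$. We write $\PH,\PD$ for the orthogonal projections onto $\cH,\mathcal D$. For a random $A\in\mathbb S$, let $\|A\|_\tau=(\E\tau(A^2))^{1/2}$. For $A\in\mathbb S$, let $[A]$ be the form $\sum_{S,T}A_{S,T}x_Sx_T$. Thus $[Z]=0$ for $Z\in\cZ$, and $f_Y=[G]/N$ when $\theta=0$. The orthonormal polynomials of $\nu$ are $U_0=1$, $U_1=x$, $U_{j+1}=xU_j-U_{j-1}$. We use that $\|h(A)-h(B)\|_F\le\operatorname{Lip}(h)\|A-B\|_F$ for $h:\R\to\R$ and $A,B\in\mathbb S$.

\section{Proof overview}
Here we deduce the main results from three inputs: Theorem~\ref{thm:exact}, proved in Section~\ref{sec:exact}; Proposition~\ref{prop:se}, proved in Section~\ref{sec:se}; and Lemma~\ref{lem:scalar}, proved in Section~\ref{sec:scalar}. The noise is Gaussian except in Section~\ref{sec:univ}.

\subsection{Primal and dual witnesses}
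Fix $\omega\in(-2,\omega_k]$, so that $p=p(\omega)\ge1-\delta$. Define the Lipschitz function $r$ by
\begin{equation}\label{eq:r}
(x-\omega)_+=m_++px+r(x),\qquad\text{so that}\qquad(\omega-x)_+=m_--(1-p)x+r(x).
\end{equation}
In $L^2(\nu)$ we have $r=\sum_{j\ge2}r_jU_j$. Put $\rho^2=\sum_jr_j^2$ and
\[
\kappa=1-\frac{1-\delta}{\delta p^2}\rho^2,\qquad
\Psi(c)=\kappa+\frac{1-\delta}{\delta p^2}\sum_{j\ge2}r_j^2c^j,\qquad c_0=\sqrt\kappa,\quad c_{t+1}=\Psi(c_t).
\]
Set also
\[
v=\frac{p\sqrt\kappa}{m_+},\qquad\sigma^2=\frac{p^2+\rho^2}{m_+^2},\qquad
\lambda=\frac{m_-}{\delta\sqrt\kappa},\qquad\mu=\frac{(p-1+\delta)m_+}{p\,\delta\sqrt\kappa}.
\]

\begin{lemma}\label{lem:scalar}
We have $0<\kappa<1$, $c_t\to1$, and $v=\lambda+\mu\sigma^2$. At $\omega=\omega_k$, we have $\mu=0$ and $v=\lambda=\lambda_k$.
\end{lemma}

Consider the iteration
\begin{equation}\label{eq:iter}
V_0=G,\qquad V_{t+1}=\sqrt\kappa\,G+\frac1{\delta p}(\PH-\delta\PD)\,r(V_t).
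\end{equation}
For each fixed $t$, the matrix $V_t$ is a regular function of $w$ with values in $\mathcal D$.

\begin{proposition}[State evolution]\label{prop:se}
Fix $t\ge0$. The expected spectral measure of $V_{t+1}-V_t$ converges weakly to the centered semicircle law of variance $2(1-c_t)$. Moreover,
\[
\|r(V_t)-\PD r(V_t)\|_\tau\to0,\qquad\E\tau(G\,r(V_t))\to0,\qquad\|\PH r(V_t)\|_\tau^2\to\delta\rho^2 .
\]
\end{proposition}

\begin{proposition}\label{prop:witness}
For every $\varepsilon>0$, the following hold with probability tending to one.
\begin{enumerate}[label=\textup{(\alph*)}]
\item There is $H\in\cH$ with $I+H\succeq0$, $\tau(GH)\ge v-\varepsilon$ and $\tau(H^2)\le\sigma^2+\varepsilon$.
\item There are $H_0\in\cH$ and $Z\in\cZ$ with $(\lambda+\varepsilon)I-G+\mu H_0+Z\succeq0$ and $\tau(H_0^2)\le\sigma^2+\varepsilon$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix $\eta>0$ and a large $t$, and write $R=r(V_t)$. Define
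\[
H_0=\frac{pV_{t+1}+\PD R}{m_+},\qquad X^+=I+H_0,\qquad X^-=\lambda I+\frac{m_+H_0-V_{t+1}}{\delta\sqrt\kappa}.
\]
By~\eqref{eq:iter}, $m_+H_0=p\sqrt\kappa\,G+\PH R/\delta$, so $H_0\in\cH$. It follows that
\[
\PH V_{t+1}=\delta\sqrt\kappa\,G+\frac{(1-\delta)m_+}{p}H_0,
\qquad\text{and hence}\qquad
X^-\in\lambda I-G+\mu H_0+\cZ .
\]
Since $\|G\|_\tau\to1$, Proposition~\ref{prop:se} gives
\[
\E\tau(GH_0)\to v,\qquad\E\tau(H_0^2)\to\frac{p^2\kappa+\rho^2/\delta}{m_+^2}=\sigma^2 .
\]
Both traces have variance $O(N^{-2})$, by regularity and the Gaussian Poincar\'e inequality. So they converge in probability.

By~\eqref{eq:r},
\begin{align*}
m_+X^+&=(V_t-\omega)_++p(V_{t+1}-V_t)-(R-\PD R),\\
\delta\sqrt\kappa\,X^-&=(\omega-V_t)_+-(1-p)(V_{t+1}-V_t)-(R-\PD R).
\end{align*}
In each line the first term is positive semidefinite, and the last tends to zero in $\|\cdot\|_\tau$. The limiting spectrum of $V_{t+1}-V_t$ lies in an interval that shrinks to $\{0\}$ as $t\to\infty$. Choose $t$ large in terms of $\eta$. Weyl's inequalities then show that the expected fraction of eigenvalues of $X^\pm$ below $-\eta$ tends to zero.

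Apply Theorem~\ref{thm:exact} to both matrices. The correction of $X^-$ in $\cZ$ gives (b) when $4\eta\le\varepsilon$. If $H_1\in\cH$ is the correction of $X^+$, then $H=(H_0+H_1)/(1+4\eta)$ gives (a) for small $\eta$.
\end{proof}

Each $H\in\cH$ with $I+H\succeq0$ defines a pseudo-expectation $\pE_H$ on the cube. Set $\pE_H1=1$, $\pE_Hx_{S\cup T}=H_{S,T}$ for disjoint $k$-sets, and $\pE_Hx_A=0$ for $0<|A|<2k$. Its moment matrix $(\pE_Hx_{S\triangle T})_{|S|,|T|\le k}$ is $I\oplus(I+H)\succeq0$, and
\begin{equation}\label{eq:primal}
\pE_H[G]=N\tau(GH).
\end{equation}

\subsection{The threshold for Gaussian noise}
Let $F(x)=\langle\cG,x^{\otimes2k}\rangle$. Let $w_A$ be the sum of the entries of $\cG$ over the orderings of $A$, divided by $\sqrt{(2k)!}$. Then
\begin{equation}\label{eq:F}
F=a[G]+F',\qquad a=\frac{\sqrt{(2k)!\,N}}q,\qquad aN=(1+o(1))\,\alpha_dd^k,
\end{equation}
where $F'$ collects the terms with a repeated index. We work on the sphere of radius $\sqrt d$. It contains the cube, and pseudo-expectations on the cube are pseudo-expectations on this sphere. Fix $x^*$ on the sphere and put $z=\langle x,x^*\rangle/d$. Since $1-z^2$ is a sum of squares of linear forms modulo the constraint,
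\begin{equation}\label{eq:z}
0\le\pE z^{2k}\le\pE z^2\le1 .
\end{equation}

\begin{lemma}\label{lem:upper}
Uniformly over pseudo-expectations on the sphere of radius $\sqrt d$,
\[
\frac{|\pE F'|}{aN}=o_{\mathbb P}(1),\qquad\frac{\pE F}{aN}\le\lambda_k\bigl(1-\pE z^{2k}\bigr)+o_{\mathbb P}(1).
\]
\end{lemma}

\begin{proof}
Assign each tuple with a repeated index to its first pair of positions carrying equal indices. This writes $F'$ as a sum of $\binom{2k}2$ terms
\[
\sum_{i=1}^dx_i^2\,\bigl\langle x^{\otimes(k-1)},\cG_i\,x^{\otimes(k-1)}\bigr\rangle ,
\]
where each $d^{k-1}\times d^{k-1}$ matrix $\cG_i$ has independent entries that are standard Gaussian or zero. With probability tending to one, all these matrices have norm at most $Cd^{(k-1)/2}$. Then $Cd^{(k-1)/2}\|x\|_2^{2k}\pm F'$ is a sum of squares. As $aN\asymp d^{3k/2}$, the first claim follows.

Choose orthonormal coordinates $y$ with $y_1=\sqrt d\,z$. By rotation invariance, $F$ has a decomposition~\eqref{eq:F} in these coordinates with the same law. Proposition~\ref{prop:witness}(b) at $\omega=\omega_k$ and the first claim give
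\[
\frac{\pE F}{aN}\le\frac{\lambda_k+\varepsilon}N\,\pE\sum_{|S|=k}y_S^2+o_{\mathbb P}(1).
\]
The form $\|y\|_2^{2k}-y_1^{2k}-k!\sum_Sy_S^2$ is a sum of squares of monomials. Hence $k!\,\pE\sum_Sy_S^2\le d^k(1-\pE z^{2k})$. Since $k!N\sim d^k$ and $\varepsilon$ is arbitrary, the second claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sphere}, and of Theorem~\ref{thm:main} for Gaussian noise]
After rescaling, the objective of Theorem~\ref{thm:sphere} is $(1+o(1))F/(aN)+\theta z^{2k}$. On the cube, every monomial has $|\pE x_A|\le1$, and a fraction $O(1/d)$ of the terms of $z^{2k}$ repeat an index. Therefore
\begin{equation}\label{eq:signal}
\pE f_Y=N^{-1}\pE[G]+\theta\,\pE z^{2k}+O(\theta/d).
\end{equation}
In both problems, Lemma~\ref{lem:upper} and~\eqref{eq:z} bound the value by $\max\{\theta,\lambda_k\}+o_{\mathbb P}(1)$. Evaluation at $x^*$ attains $\theta-o_{\mathbb P}(1)$. By Proposition~\ref{prop:witness}(a) at $\omega=\omega_k$ and~\eqref{eq:primal}, the functional $\pE_H$ attains at least $\lambda_k-\varepsilon-o_{\mathbb P}(1)$. This proves convergence of the value $\mathrm{val}(\theta)$.

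For a maximizer $\pE$ at $\theta$ and any fixed $\theta'\ge0$,
\[
\mathrm{val}(\theta')\ge\mathrm{val}(\theta)+(\theta'-\theta)\,\pE z^{2k}-O(1/d).
\]
Take $\theta'$ strictly between $\theta$ and $\lambda_k$. If $\theta>\lambda_k$, this gives $\pE z^{2k}\pto1$, and~\eqref{eq:z} gives $\pE z^2\pto1$. If $\theta<\lambda_k$, it gives $\pE z^{2k}\pto0$. The univariate polynomial $\varepsilon+\varepsilon^{1-k}z^{2k}-z^2$ is nonnegative, hence a sum of squares, so $\pE z^2\pto0$.
\end{proof}

\subsection{Universality}\label{sec:univ}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
The last paragraph above used only~\eqref{eq:signal} and convergence of the value for all $\theta$. So it suffices to prove that convergence.

Write $y=(\pE x_A)_{1\le|A|\le2k}$, and let $M(y)$ be the moment matrix, of size $N'=\sum_{j\le k}\binom dj\sim N$. The feasible set $\mathcal K=\{y:M(y)\succeq0\}$ has $0$ in its interior and satisfies $|y_A|\le1$. Put $\mathcal B(y)=-\log\det M(y)$. For $\gamma>0$, define
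\[
\Phi(h)=\max_{y\in\mathcal K}\langle h,y\rangle,\qquad\Phi_\gamma(h)=\max_{y\in\mathcal K}\bigl\{\langle h,y\rangle-\gamma\mathcal B(y)\bigr\}.
\]
Then $\SOS(f_Y)=\Phi(h)$, where $h_A=qN^{-3/2}Y_A$ for $|A|=2k$ and $h_A=0$ otherwise. The Efron--Stein inequality gives $\Var\Phi(h)=O(1/N)$, so we need only compare expectations.

The matrix $M(y)$ has unit diagonal, so $\mathcal B\ge0$. Also $M((1-\varepsilon)y)\succeq\varepsilon I$ on $\mathcal K$. With $\gamma=\gamma_0/N'$, this gives
\begin{equation}\label{eq:sandwich}
(1-\varepsilon)\Phi-\gamma_0\log(1/\varepsilon)\le\Phi_\gamma\le\Phi .
\end{equation}
Let $y$ be the maximizer in $\Phi_\gamma(h)$, and let $\|\xi\|_y^2=\mathrm D^2\mathcal B(y)[\xi,\xi]$. We use two standard properties of the log-determinant~\cite{NN}: $|\mathrm D^3\mathcal B(y)[\xi,\xi,\xi]|\le2\|\xi\|_y^3$, and $y\pm\xi\in\mathcal K$ whenever $\|\xi\|_y\le1$. The second implies $|\xi_A|\le\|\xi\|_y$ for all $\xi$. For $\xi=(\nabla^2\mathcal B(y))^{-1}e_A$ we have $\|\xi\|_y^2=\xi_A$, and so $\|\xi\|_y\le1$. Differentiating the equation $h=\gamma\nabla\mathcal B(y)$ twice gives
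\[
|\partial_A^3\Phi_\gamma(h)|=\gamma^{-2}\,|\mathrm D^3\mathcal B(y)[\xi,\xi,\xi]|\le2\gamma^{-2}.
\]
Now replace the $O(N^2)$ variables $w_A$ by standard Gaussians one at a time. By Taylor's theorem, $\E\Phi_\gamma$ changes in total by at most
\[
CN^2\cdot\gamma^{-2}\cdot N^{-9/2}\max_A\E|w_A|^3=o(\gamma_0^{-2}).
\]
In the Gaussian case $\E\Phi\to\max\{\theta,\lambda_k\}$, by convergence in probability and the variance bound. Use~\eqref{eq:sandwich}, and let $d\to\infty$, then $\gamma_0\to0$, then $\varepsilon\to0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:xor}]
Let $\pi=n/\binom d{2k}$, so that $\pi N\sim n/n_*\to\infty$. Put $Y_A=b_A/\sqrt{\pi(1-\pi\epsilon^2)}$ if $A$ is a clause, and $Y_A=0$ otherwise. This has the form~\eqref{eq:model}, with signal strength tending to $\theta$ and $\E|w_A|^3=O(\pi^{-1/2})=o(\sqrt N)$. By~\eqref{eq:signal}, an $o(1)$ change of $\theta$ changes the objective by $o(1)$. The number of clauses is $(1+o_{\mathbb P}(1))n$. Hence the fraction of satisfied clauses is $\frac12+(\frac12+o_{\mathbb P}(1))\sqrt{n_*/n}\,f_Y(x)$, and Theorem~\ref{thm:main} applies.
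\end{proof}

\subsection{The cone of sums of squares}
\begin{proof}[Proof of Theorem~\ref{thm:cone}]
Take $\omega=\omega_k'$. Then~\eqref{eq:varsigma} says $\lambda=\chi\mu$, and Lemma~\ref{lem:scalar} gives $v=\mu(\chi+\sigma^2)$. Consequently,
\begin{equation}\label{eq:match}
\frac{\lambda^2}\chi+\mu^2\sigma^2=\frac{v^2}{\chi+\sigma^2}=\mu v=\frac{p-1+\delta}\delta=1-\varsigma_k .
\end{equation}
Let $D=\binom{d+2k-1}{2k}$, and let $\Sigma^*$ be the dual cone of $\Sigma=\Sigma_{d,2k}$. The form $F$ in~\eqref{eq:F} is standard Gaussian in the space of forms. By Moreau's decomposition,
\[
\sdim(\Sigma)+\sdim(\Sigma^*)=D,\qquad
\|\Pi_{\Sigma^*}F\|=\min_{P\in\Sigma}\|F+P\|=\max_{\Theta\in\Sigma^*,\ \|\Theta\|\le1}\langle F,\Theta\rangle .
\]
Since $\|F\|^2/D$ is uniformly integrable, it suffices to show $\|\Pi_{\Sigma^*}F\|^2/D\pto1-\varsigma_k$.

For $H\in\cH$ and $s\in\R$, expanding in monomials gives
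\[
\bigl\|[sI+H]\bigr\|^2=\frac N{k!^2}\Bigl(\frac{s^2}\chi+\tau(H^2)\Bigr).
\]
Also $a^2N/k!^2=N^2/q\sim D$ and $\E\|F'\|^2=o(D)$. Let $P$ be $a$ times the form of the positive semidefinite matrix in Proposition~\ref{prop:witness}(b). Then $F+P=a[(\lambda+\varepsilon)I+\mu H_0]+F'$, so
\[
\|\Pi_{\Sigma^*}F\|^2/D\le(\lambda+\varepsilon)^2/\chi+\mu^2(\sigma^2+\varepsilon)+o_{\mathbb P}(1).
\]
For the lower bound, take $H$ from Proposition~\ref{prop:witness}(a) and $\Theta=\pE_Hx^{\otimes2k}\in\Sigma^*$. On tuples with a repeated index, $\Theta$ equals $1$ if all multiplicities are even, and $0$ otherwise. There are $((2k-1)!!+o(1))d^k$ tuples of the first kind. Therefore
\[
\|\Theta\|^2=k!^2N\bigl(\tau(H^2)+\chi+o(1)\bigr),\qquad\langle F,\Theta\rangle=aN\bigl(\tau(GH)+o_{\mathbb P}(1)\bigr).
\]
This gives $\|\Pi_{\Sigma^*}F\|^2/D\ge(v-\varepsilon)^2/(\chi+\sigma^2+\varepsilon)-o_{\mathbb P}(1)$. Let $\varepsilon\to0$ and use~\eqref{eq:match}.
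\end{proof}

\section{Proof of the exactification theorem}\label{sec:exact}
We will add to $X$ a low rank matrix $\Delta$ that lifts its outlying eigenvalues. The projection $\PH\Delta$ equals $\delta\Delta$ plus partial transposes of $\Delta$, and the task is to show that these have small operator norm. We use three facts.
\begin{enumerate}[label=\textup{(G\arabic*)}]
\item (Pisier~\cite[Theorem~2.2]{Pis}.) Let $w,w'$ be independent standard Gaussian vectors, and let $\Xi$ be a Lipschitz map into a finite dimensional space. For any seminorm, $\E\|\Xi(w)-\E\Xi\|\le\frac\pi2\E\|\mathrm D\Xi(w)[w']\|$.
\item If the covariance of one centered Gaussian vector is dominated by that of another, then the expectation of any seminorm is smaller for the first. This follows from Jensen's inequality.
\item (Bandeira, Boedihardjo and van Handel~\cite{BBvH}.) A centered $M\times M$ Gaussian matrix $\Xi$, whose entries have covariance operator $\mathrm{Cov}(\Xi)$, satisfies
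\[
\E\|\Xi\|_{\op}\le C\Bigl(\|\E\,\Xi\Xi^\top\|_{\op}^{1/2}+\|\E\,\Xi^\top\Xi\|_{\op}^{1/2}+\|\mathrm{Cov}(\Xi)\|_{\op}^{1/2}(\log M)^{3/2}\Bigr).
\]
\end{enumerate}

\subsection{Partial transposes of a low rank Gaussian matrix}
Let $\iota:\R^N\to(\R^d)^{\otimes k}$ be the isometry that sends $e_S$ to $k!^{-1/2}$ times the sum of $e_{i_1}\otimes\cdots\otimes e_{i_k}$ over the orderings of $S$. Write $\hat A=\iota A\iota^\top$. For a matrix $B$ on $(\R^d)^{\otimes k}$, let $\Tr_1B$ be its partial trace over one tensor factor. Let $B^{(j)}$ be obtained from $B$ by exchanging its last $j$ row indices with its last $j$ column indices.

For disjoint $S,T$, the entry $(\iota^\top\hat A^{(j)}\iota)_{S,T}$ is the average of $A_{S',T'}$ over the $\binom kj^2$ ways to exchange $j$ elements between $S$ and $T$. Hence, for $A\in\mathbb S$,
\begin{equation}\label{eq:pt}
(\PH-\delta\PD)A=\frac\delta2\sum_{j=1}^{k-1}\binom kj^2\,\PD\bigl(\iota^\top\hat A^{(j)}\iota\bigr).
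\end{equation}
We extend $\PD$ to all $N\times N$ matrices as the entrywise product with
\[
\mathbf 1\{S\cap T=\emptyset\}=\sum_{j=0}^k(-1)^j\binom{|S\cap T|}j .
\]
The $j$th binomial is a Gram matrix with diagonal $\binom kj$. Thus $\|\PD A\|_{\op}\le2^k\|A\|_{\op}$.

\begin{lemma}\label{lem:pt}
Let $P\in\mathbb S$ be an orthogonal projection, let $W$ be an $N\times N$ matrix with i.i.d.\ $N(0,1)$ entries, and put $\Xi=(PW+W^\top P)/\sqrt N$. Uniformly in $P$,
\[
\E\|\Xi-\PD\Xi\|_{\op}+\E\|\PH\Xi-\delta\Xi\|_{\op}\le C\bigl(\|\Tr_1\hat P\|_{\op}/d\bigr)^{1/2}+o(1).
\]
\end{lemma}

\begin{proof}
Each matrix to which we apply (G3) has covariance at most $1/N$, so the last term there is $o(1)$.

Let $B=(PW-\PD(PW))/\sqrt N$. Then $\E BB^\top$ is the entrywise product of $P$ with the Gram matrix
\[
N^{-1}\#\{T:\ T\cap S\ne\emptyset,\ T\cap S'\ne\emptyset\},
\]
whose diagonal is at most $k^2/d$. The matrix $\E B^\top B$ is diagonal with entries at most $k^2/d$. So (G3) gives $\E\|\Xi-\PD\Xi\|_{\op}=o(1)$.

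By~\eqref{eq:pt} and (G2), it remains to bound $B=(\hat PW')^{(j)}/\sqrt N$ for $1\le j\le k-1$, where $W'$ is a $d^k\times d^k$ matrix with i.i.d.\ $N(0,1)$ entries. Let $\hat P_i$ be the partial trace of $\hat P$ over $i$ factors; by symmetry their choice does not matter. Computing entries gives
\[
\E BB^\top=\frac{d^{k-j}}N\,\hat P_j\otimes I,\qquad\E B^\top B=\frac{d^j}N\,I\otimes\hat P_{k-j}.
\]
Both $j$ and $k-j$ are positive, and $\|\hat P_i\|_{\op}\le d^{i-1}\|\Tr_1\hat P\|_{\op}$ for $i\ge1$. Both matrices therefore have norm at most $C\|\Tr_1\hat P\|_{\op}/d$, and (G3) applies.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:exact}}
Let $P$ be the spectral projection of $X$ on $(-\infty,-2\eta)$, so that $\E\tau(P)\to0$. For any Lipschitz $h$, the mean $\E h(X)$ is a multiple of $I$. Indeed, sign changes cancel the off-diagonal entries, and permutations act transitively on the diagonal.

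We first show that
\begin{equation}\label{eq:flat}
\E\|\Tr_1\hat P\|_{\op}=o(d).
\end{equation}
Choose a $1/\eta$-Lipschitz function $\psi$ with $\mathbf 1_{(-\infty,-2\eta)}\le\psi\le\mathbf 1_{(-\infty,-\eta)}$, and put $Q=\psi(X)\succeq P$. Then $\E Q=o(1)I$, so $\|\Tr_1\E\hat Q\|_{\op}=o(d)$. The map $w\mapsto\hat Q$ is $L/(\eta\sqrt N)$-Lipschitz. With $W'$ as above, (G1) and (G2) give
\[
\E\|\Tr_1(\hat Q-\E\hat Q)\|_{\op}\le\frac{\pi L}{2\eta\sqrt N}\,\E\|\Tr_1W'\|_{\op}\le\frac{CL}\eta ,
\]
because $\Tr_1W'$ is a $d^{k-1}\times d^{k-1}$ matrix with i.i.d.\ $N(0,d)$ entries. This proves~\eqref{eq:flat}.

Next choose a smooth $1$-Lipschitz function $\varphi\ge0$ that vanishes on $[-2\eta,\infty)$ and satisfies $x+\varphi(x)\ge-3\eta$. Put $\Delta=\varphi(X)$, so that $X+\Delta\succeq-3\eta I$. In an eigenbasis of $X$, the derivative of $A\mapsto\varphi(A)$ multiplies entries by divided differences of $\varphi$. These vanish when both eigenvalues are at least $-2\eta$. Hence, for almost every $w$, the derivative $\mathrm D\Delta(w)$ has norm at most $L/\sqrt N$ and takes values in
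\[
\mathcal T=\{A\in\mathbb S:(I-P)A(I-P)=0\},\qquad\dim\mathcal T\le N\operatorname{rank}P .
\]
Write $\E\Delta=eI$. The Gaussian Poincar\'e inequality gives $\|\Delta-eI\|_\tau^2\le L^2\,\E\tau(P)\to0$. Since $\Delta$ vanishes on the kernel of $P$, we also have $e^2(1-\E\tau(P))\le\|\Delta-eI\|_\tau^2$. Thus $e\to0$ and $\|\Delta\|_\tau\to0$.

Given $w$, and for $A\in\mathbb S$,
\[
\Var_{w'}\langle A,\mathrm D\Delta(w)[w']\rangle\le\frac{L^2}N\|\Pi_{\mathcal T}A\|_F^2\le\frac{2L^2}N\|PA\|_F^2\le\Var_W\langle A,L\Xi\rangle ,
\]
where $\Xi$ is as in Lemma~\ref{lem:pt}. Combining (G1), (G2), Lemma~\ref{lem:pt}, \eqref{eq:flat} and $e\to0$, we obtain
\[
\E\|\PD\Delta-\Delta\|_{\op}\to0,\qquad\E\|\PH\Delta-\delta\Delta\|_{\op}\to0 .
\]
The matrices $H=\PH\Delta/\delta\in\cH$ and $Z=(\PD-\PH)\Delta/(1-\delta)\in\cZ$ therefore both differ from $\Delta$ by $o_{\mathbb P}(1)$ in operator norm. They tend to zero in $\|\cdot\|_\tau$ because $\Delta$ does. \qed

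\section{Proof of state evolution}\label{sec:se}
We approximate the iterates by polynomials in $w$ indexed by diagrams. Prime diagrams will behave as free semicircular elements, and Chebyshev polynomials of them will be composite. The operator $\PH-\delta\PD$ turns composite diagrams back into prime ones, which closes the induction.

\subsection{Prime and composite diagrams}
Let $S,T$ be disjoint $k$-sets. A \emph{diagram} from $S$ to $T$ is a nonempty set $\Gamma$ of $2k$-subsets of $[d]$, called \emph{nodes}, with the following properties.
\begin{enumerate}[label=\textup{(D\arabic*)}]
\item Each index in $S\cup T$ lies in exactly one node; these indices are the \emph{legs}. Every other index lies in zero or two nodes.
\item For every nonempty $B\subset\Gamma$, the set $\partial B$ of indices lying in exactly one node of $B$ has size at least $2k$.
\end{enumerate}
By (D1), $\Gamma$ uses $k(|\Gamma|+1)$ indices. For $\emptyset\ne B\subsetneq\Gamma$, let $e(B)$ count the indices shared by $B$ and $\Gamma\setminus B$, and let $\ell(B)$ count the legs in $B$. Applying (D2) to $B$ and its complement gives
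\begin{equation}\label{eq:cut}
e(B)\ge k+|\ell(B)-k| .
\end{equation}
Call $\Gamma$ \emph{composite} for $(S,T)$ if some such $B$ has $e(B)=k$ and set of legs exactly $S$. Otherwise call it \emph{prime}. This notion is symmetric in $S$ and $T$.

\begin{lemma}\label{lem:nocross}
A diagram is composite for at most one partition of its legs into two $k$-sets.
\end{lemma}

\begin{proof}
Suppose $B$ and $B'$ witness two different partitions. They divide $\Gamma$ into four parts, each containing a leg. By (D2), the boundaries of the parts have total size at least $8k$. But each leg is counted once. Every other boundary index is counted twice and crosses $B$ or $B'$. So the total is at most $2k+2(k+k)=6k$.
\end{proof}

A \emph{diagram matrix} is a matrix in $\mathcal D$ of the form
\[
A_{S,T}=\sum_\Gamma a(\Gamma,S,T)\,N^{-|\Gamma|/2}\prod_{E\in\Gamma}w_E ,
\]
where $a$ depends only on the type of $(\Gamma,S,T)$ under relabeling, does not depend on $d$, and is nonzero for finitely many types. We call $A$ prime or composite if all diagrams with $a\ne0$ are. For example, $G$ is prime. Distinct monomials are orthogonal. So, for two diagram matrices and any $S$,
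\begin{equation}\label{eq:ip}
\langle A,A'\rangle:=\lim_{d\to\infty}\E\tau(AA')=\lim_{d\to\infty}\sum_{T,\Gamma}a(\Gamma,S,T)\,a'(\Gamma,T,S)\,N^{-|\Gamma|}.
\end{equation}
The limit exists because each type occurs $(\mathrm{const}+o(1))d^{k|\Gamma|}$ times in the sum. Prime and composite matrices are orthogonal for this inner product.

\begin{lemma}\label{lem:reshuffle}
If $K,K'$ are composite, then $(\PH-\delta\PD)K$ is prime, and
\[
\langle\PH K,\PH K'\rangle=\delta\langle K,K'\rangle,\qquad
\bigl\langle(\PH-\delta\PD)K,(\PH-\delta\PD)K'\bigr\rangle=\delta(1-\delta)\langle K,K'\rangle .
\]
\end{lemma}

\begin{proof}
The entry of $(\PH-\delta\PD)K$ at $(S,T)$ is $\delta$ times the sum of $K_{S',T'}$ over the other partitions $\{S',T'\}$ of $S\cup T$. By Lemma~\ref{lem:nocross}, the diagrams that occur are prime for $(S,T)$. Orthogonality gives $\langle\PH K-\delta K,K'\rangle=0$. Both identities follow, because $\PH$ is an orthogonal projection.
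\end{proof}

For a prime matrix $A$, expand the entry $(A^j)_{S,T}$ as a sum over $S=R_0,R_1,\dots,R_j=T$ and diagrams $\Gamma_i$ from $R_{i-1}$ to $R_i$. Let $A^{\circ j}$ retain only the \emph{self-avoiding} terms. In these, consecutive diagrams $\Gamma_i,\Gamma_{i+1}$ share only the indices in $R_i$, and other pairs share none.

The union of the $\Gamma_i$ is then a diagram. Indeed, (D1) is clear. For (D2), when two diagrams are joined along a $k$-set and $B_1,B_2$ are nonempty subsets of them,
\[
|\partial(B_1\cup B_2)|\ge|\partial B_1|+|\partial B_2|-2k\ge2k .
\]
So $A^{\circ j}$ is a composite diagram matrix for $j\ge2$.

\subsection{A Wick formula}
\begin{lemma}\label{lem:wick}
Let $A_1,\dots,A_s$ be prime matrices and $j_1,\dots,j_s\ge1$. List $A_1$ $j_1$ times, then $A_2$ $j_2$ times, and so on, to form a sequence $B_1,\dots,B_m$ divided into $s$ blocks. Then
\[
\lim_{d\to\infty}\E\tau\bigl(A_1^{\circ j_1}\cdots A_s^{\circ j_s}\bigr)=\sum_\pi\prod_{\{i,j\}\in\pi}\langle B_i,B_j\rangle ,
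\]
where $\pi$ ranges over the noncrossing pairings of $[m]$ with no pair inside a block.
\end{lemma}

\begin{proof}
Expand the trace over sequences $R_0,R_1,\dots,R_m=R_0$ and prime diagrams $\Gamma_i$ from $R_{i-1}$ to $R_i$. A term has zero mean unless every node occurs in at least two of the $\Gamma_i$, so assume this. There are finitely many types of such configurations. A type with $b$ distinct indices and $n=\sum_i|\Gamma_i|$ contributes $O(d^{\,b-k-kn/2})$. We first ignore self-avoidance and classify the types that contribute.

\emph{Counting indices.} Call an index of $\Gamma_i$ \emph{past} if it lies in $R_0$ or in some $\Gamma_j$ with $j<i$. Call it \emph{future} if it lies in $R_0$ or in some $\Gamma_j$ with $j>i$. Every index of $\Gamma_i$ is past or future, since its node occurs elsewhere. Let $M_i$ be the set of those that are both. An index outside $R_0$ fails to be past exactly once, and fails to be future exactly once. Hence
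\[
2(b-k)=\sum_i\bigl(k(|\Gamma_i|+1)-|M_i|\bigr).
\]
Let $B\subset\Gamma_i$ be the set of nodes that occur earlier; the other nodes occur later. The indices of $R_{i-1}$ are past and those of $R_i$ are future. So $M_i$ contains the indices shared by $B$ and its complement, the legs of $R_{i-1}$ outside $B$, and the legs of $R_i$ in $B$.

By~\eqref{eq:cut} and primality, $|M_i|>k$ unless $B=\emptyset$ or $B=\Gamma_i$. In those two cases $|M_i|\ge k$. Thus $b\le k+kn/2$. Equality holds only if every step $i$ is of one of two kinds:
\begin{itemize}
\item \emph{up}: no node of $\Gamma_i$ occurs earlier, and the only past indices are those of $R_{i-1}$;
\item \emph{down}: every node of $\Gamma_i$ occurs earlier, and the only future indices are those of $R_i$.
\end{itemize}

\emph{The case of equality.} Step $1$ is up and step $m$ is down, so some up step $i$ is followed by a down step. Put $B=\Gamma_i\cap\Gamma_{i+1}$. An index of $R_i$ first appears in $\Gamma_i$. The node of $\Gamma_{i+1}$ containing it occurs earlier, and so belongs to $B$. Thus $B$ contains all the legs $R_i$ of both diagrams.

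Suppose $B\ne\Gamma_i$. The nodes of $\Gamma_i\setminus B$ occur after step $i+1$. The indices they share with $B$ are therefore future at step $i+1$, and lie in $R_{i+1}$. So $e(B)\le k$ in $\Gamma_i$, and~\eqref{eq:cut} forces $e(B)=\ell(B)=k$. This makes $\Gamma_i$ composite, a contradiction.

Suppose $B\ne\Gamma_{i+1}$. The nodes of $\Gamma_{i+1}\setminus B$ occur before step $i$, so the indices they share with $B$ lie in $R_{i-1}$. In the same way, $\Gamma_{i+1}$ is composite, again a contradiction.

Hence $\Gamma_i=\Gamma_{i+1}$ and $R_{i+1}=R_{i-1}$. The indices of $\Gamma_i$ outside $R_{i-1}$ occur in no other step, and neither do its nodes. Deleting these two steps leaves a shorter configuration with $b=k+kn/2$.

By induction, the contributing configurations are walks around a tree. The vertices of the tree are disjoint $k$-sets, and its edges are diagrams whose remaining indices are all distinct. Each edge is traversed once in each direction, which defines a noncrossing pairing $\pi$.

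\emph{Summation.} In such a walk every node occurs exactly twice, so the monomial has mean one. A block is self-avoiding exactly when it repeats no edge, that is, when it contains no pair of $\pi$. Given $\pi$, choose $R_0$, which cancels the factor $1/N$ in $\tau$. Then choose the edges in the order of their first traversal. Avoiding the $O(1)$ indices already used does not affect the limit~\eqref{eq:ip}, so the pair $\{i,j\}$ contributes $\langle B_i,B_j\rangle$.
\end{proof}

\begin{corollary}\label{cor:cheb}
Let $A,A'$ be prime. The expected spectral measure of $A$ converges, with all moments, to the centered semicircle law of variance $\langle A,A\rangle$. For $i,j\ge1$,
\[
\langle A^{\circ i},A'^{\circ j}\rangle=\mathbf 1\{i=j\}\,\langle A,A'\rangle^j .
\]
If $\langle A,A\rangle=1$, then $\|U_j(A)-A^{\circ j}\|_\tau\to0$.
\end{corollary}

\begin{proof}
The first two claims are special cases of Lemma~\ref{lem:wick}. For the last, the lemma shows that $\E\tau(A^{\circ j}A^i)$ tends to $0$ for $i<j$ and to $1$ for $i=j$. Since $U_j$ is monic, $\E\tau(A^{\circ j}U_j(A))\to1$. Both $\|A^{\circ j}\|_\tau$ and $\|U_j(A)\|_\tau$ also tend to $1$.
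\end{proof}

\subsection{Proof of Proposition~\ref{prop:se}}
For large $J$, let $\tilde r=\sum_{j=2}^J\tilde r_jU_j$ be the truncation of $r$, rescaled to have norm $\rho$ in $L^2(\nu)$. Define
\[
\tilde V_0=G,\qquad K_t=\sum_{j=2}^J\tilde r_j\tilde V_t^{\circ j},\qquad\tilde V_{t+1}=\sqrt\kappa\,G+\frac1{\delta p}(\PH-\delta\PD)K_t .
\]
By Lemma~\ref{lem:reshuffle} and induction, every $\tilde V_t$ is prime and every $K_t$ is composite. Since $G\in\cH$ is prime, it is orthogonal to both $K_t$ and $\PH K_t$.

Lemma~\ref{lem:reshuffle} and Corollary~\ref{cor:cheb} now give, by induction,
\[
\langle K_t,K_t\rangle=\rho^2,\qquad\langle\tilde V_{t+1},\tilde V_{t+1}\rangle=\kappa+\frac{1-\delta}{\delta p^2}\rho^2=1 .
\]
They also show that $\tilde c_t=\langle\tilde V_t,\tilde V_{t+1}\rangle$ satisfies
\[
\tilde c_0=\sqrt\kappa,\qquad\tilde c_{t+1}=\kappa+\frac{1-\delta}{\delta p^2}\sum_j\tilde r_j^2\,\tilde c_t^{\,j}.
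\]
So $\tilde c_t\to c_t$ as $J\to\infty$. The matrix $\tilde V_{t+1}-\tilde V_t$ is prime, so its limiting law is the semicircle of variance $2(1-\tilde c_t)$. Moreover,
\[
\PD K_t=K_t,\qquad\langle G,K_t\rangle=0,\qquad\|\PH K_t\|_\tau^2\to\delta\rho^2 .
\]

It remains to compare the two iterations. Since $r$ is $1$-Lipschitz,
\[
\|r(V_t)-K_t\|_\tau\le\|V_t-\tilde V_t\|_\tau+\|(r-\tilde r)(\tilde V_t)\|_\tau+\|\tilde r(\tilde V_t)-K_t\|_\tau .
\]
By Corollary~\ref{cor:cheb}, the last two terms tend to $\|r-\tilde r\|_{L^2(\nu)}$ and $0$ as $d\to\infty$. Also
\[
\|V_{t+1}-\tilde V_{t+1}\|_\tau\le(\delta p)^{-1}\|r(V_t)-K_t\|_\tau .
\]
By induction on $t$, both $\|V_t-\tilde V_t\|_\tau$ and $\|r(V_t)-K_t\|_\tau$ vanish when $d\to\infty$ and then $J\to\infty$. This transfers the three limits from $K_t$ to $r(V_t)$. The Hoffman--Wielandt inequality transfers the spectral law. \qed

\section{The scalar problem}\label{sec:scalar}
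\begin{proof}[Proof of Lemma~\ref{lem:scalar}]
Let $g(x)=(x-\omega)_+=\sum_jg_jU_j$, so that $g_1=p$ and $g_j=r_j$ for $j\ge2$. Let $\partial g(x,y)=(g(x)-g(y))/(x-y)$. The recurrence for $U_j$ gives $\partial U_j=\sum_{a+b=j-1}U_a\otimes U_b$. Hence
\[
\iint\partial g(x,y)\,U_a(x)U_b(y)\,d\nu(x)\,d\nu(y)=g_{a+b+1}.
\]
This identity holds first for polynomials, then for $C^1$ functions, and then for $g$ by bounded convergence. We have $0\le\partial g\le1$, with strict inequalities on a set of positive measure. Therefore
\[
p^2+\sum_{j\ge2}jr_j^2=\iint(\partial g)^2\,d\nu\,d\nu<\iint\partial g\,d\nu\,d\nu=p .
\]
Since $p\ge1-\delta$, it follows that
\[
\Psi'(1)<\frac{(1-\delta)(1-p)}{\delta p}\le1 .
\]
As $0<1-\kappa\le\Psi'(1)/2$, we get $0<\kappa<1$. The function $\Psi$ is increasing and convex on $[0,1]$ with $\Psi(1)=1$. So $0\le1-c_{t+1}\le\Psi'(1)(1-c_t)$, and $c_t\to1$.

The two functions in~\eqref{eq:r} have product zero. Integrating this product gives $m_+m_-=p(1-p)-\rho^2$. Consequently,
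\[
\delta\sqrt\kappa\,(\lambda+\mu\sigma^2)=\frac{p\,m_+m_-+(p-1+\delta)(p^2+\rho^2)}{p\,m_+}=\frac{\delta p^2-(1-\delta)\rho^2}{p\,m_+}=\delta\sqrt\kappa\,v .
\]
At $\omega_k$ we have $\mu=0$. Thus $v=\lambda$ and $\lambda^2=v\lambda=p\,m_-/(\delta m_+)=\lambda_k^2$.
\end{proof}

We finish with the properties of the constants stated in the introduction. On $(-2,2)$,
\[
p'(\omega)=-\int_\omega^2x\,d\nu<0,\qquad p(-2)=1,\quad p(0)=\tfrac12,\quad p(2)=0 .
\]
So $\omega_k$ is well defined. It is negative for $k\ge2$ and decreases to $-2$. On $[-2,\omega_k]$, the ratio $m_-/m_+$ increases from $0$, while $\chi(p-1+\delta)/p$ decreases to $0$. This gives existence and uniqueness of $\omega_k'$.

Let $\beta=p/m_+$. Differentiation gives
\[
m_+^2\,\beta'(\omega)=\nu((\omega,2])^2\,\Var_\nu(x\mid x>\omega)>0 ,
\]
so $\beta$ increases from $1/2$ at $\omega=-2$ to $2$ as $\omega\uparrow2$. By the symmetry of $\nu$, we have $1-p(\omega)=p(-\omega)$ and $m_-(\omega)=m_+(-\omega)$. Hence
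\[
\lambda_k^2=\frac{\beta(\omega_k)}{\beta(-\omega_k)} .
\]
This shows that $\lambda_k<1$ and that $\lambda_k$ decreases to $1/2$.

For numerical evaluation, put $\omega=-2\cos\phi$. Then
\[
1-p=\frac1\pi\Bigl(\phi-\frac23\sin2\phi+\frac1{12}\sin4\phi\Bigr),\qquad
m_-=\frac4\pi\Bigl(\frac{\sin^3\phi}3-\frac{\cos\phi\,(\phi-\sin\phi\cos\phi)}2\Bigr),
\]
and $m_+=m_--\omega$. The values $\omega_2$, $\omega_3$ and $\omega_2'$ correspond to $\phi\approx1.369$, $0.987$ and $1.232$.

\begin{thebibliography}{99}\small
\bibitem{AMP} K.~Ahn, D.~Medarametla and A.~Potechin. Graph matrices: norm bounds and applications. arXiv:1604.03423.
\bibitem{AOW} S.~Allen, R.~O'Donnell and D.~Witmer. How to refute a random CSP. \emph{FOCS}, 2015.
\bibitem{ALMT} D.~Amelunxen, M.~Lotz, M.~McCoy and J.~Tropp. Living on the edge: phase transitions in convex programs with random data. \emph{Inf. Inference} 3, 2014.
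\bibitem{Aub} G.~Aubrun. Partial transposition of random states and non-centered semicircular distributions. \emph{Random Matrices Theory Appl.} 1, 2012.
\bibitem{BBvH} A.~Bandeira, M.~Boedihardjo and R.~van Handel. Matrix concentration inequalities and free probability. \emph{Invent. Math.} 234, 2023.
\bibitem{BCSvH} A.~Bandeira, G.~Cipolloni, D.~Schr\"oder and R.~van Handel. Matrix concentration inequalities and free probability II. arXiv:2406.11453.
\bibitem{BLM} M.~Bayati, M.~Lelarge and A.~Montanari. Universality in polytope phase transitions and message passing algorithms. \emph{Ann. Appl. Probab.} 25, 2015.
\bibitem{BGL} V.~Bhattiprolu, V.~Guruswami and E.~Lee. Sum-of-squares certificates for maxima of random tensors on the sphere. \emph{APPROX/RANDOM}, 2017.
\bibitem{Ble} G.~Blekherman. There are significantly more nonnegative polynomials than sums of squares. \emph{Israel J. Math.} 153, 2006.
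\bibitem{CPTX} S.~de la Cerda, A.~Potechin, M.~Tulsiani and J.~Xu. Sharp phase transition for ellipsoid fitting. arXiv:2608.12415.
\bibitem{GJJPR} M.~Ghosh, F.~Jeronimo, C.~Jones, A.~Potechin and G.~Rajendran. Sum-of-squares lower bounds for Sherrington--Kirkpatrick via planted affine planes. \emph{FOCS}, 2020.
\bibitem{HKPRSS} S.~Hopkins, P.~Kothari, A.~Potechin, P.~Raghavendra, T.~Schramm and D.~Steurer. The power of sum-of-squares for detecting hidden structures. \emph{FOCS}, 2017.
\bibitem{HSS} S.~Hopkins, J.~Shi and D.~Steurer. Tensor principal component analysis via sum-of-squares proofs. \emph{COLT}, 2015.
\bibitem{JP} C.~Jones and L.~Pesenti. Fourier analysis of iterative algorithms. arXiv:2404.07881.
\bibitem{KS} F.~Koehler and Y.~Sohn. Universality and sharp thresholds for ellipsoid fitting. arXiv:2608.27372.
\bibitem{KX} P.~Kothari and J.~Xu. Smooth trade-off for tensor PCA via sharp bounds for Kikuchi matrices. Preprint, 2025.
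\bibitem{MaP} J.~Ma and L.~Ping. Orthogonal AMP. \emph{IEEE Access} 5, 2017.
\bibitem{MiP} J.~Mingo and M.~Popa. Freeness and the partial transposes of Wishart random matrices. \emph{Canad. J. Math.} 71, 2019.
\bibitem{MW} T.~Misiakiewicz and G.~Wen. The sharp SAT/UNSAT phase transition in random ellipsoid fitting. arXiv:2608.10184.
\bibitem{MR} A.~Montanari and E.~Richard. A statistical model for tensor PCA. \emph{NeurIPS}, 2014.
\bibitem{MS} A.~Montanari and S.~Sen. Semidefinite programs on sparse random graphs and their application to community detection. \emph{STOC}, 2016.
\bibitem{NN} Y.~Nesterov and A.~Nemirovskii. \emph{Interior-Point Polynomial Algorithms in Convex Programming}. SIAM, 1994.
\bibitem{Pis} G.~Pisier. Probabilistic methods in the geometry of Banach spaces. \emph{Lecture Notes in Math.} 1206, 1986.
\bibitem{PX} A.~Potechin and J.~Xu. Sharp Lov\'asz-theta bounds on random graphs. arXiv:2609.30064.
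\bibitem{RRS} P.~Raghavendra, S.~Rao and T.~Schramm. Strongly refuting random CSPs below the spectral threshold. \emph{STOC}, 2017.
\bibitem{RSF} S.~Rangan, P.~Schniter and A.~Fletcher. Vector approximate message passing. \emph{IEEE Trans. Inform. Theory} 65, 2019.
\bibitem{WEM} A.~Wein, A.~El Alaoui and C.~Moore. The Kikuchi hierarchy and tensor PCA. \emph{FOCS}, 2019.
\end{thebibliography}
\end{document}
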